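\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=2cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Closed geodesics in Carnot groups]{Closed geodesics in Carnot groups: periodic abnormal extremals and density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Carnot group can contain a closed sub-Riemannian geodesic. Our example is a central extension of step four, the least possible step, and its closed geodesic is real analytic and strictly abnormal. We also prove that in every free Carnot group of rank at least two and step at least eleven, each horizontal loop is a uniform limit of closed geodesics.
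\end{abstract}

\maketitle

\section{Introduction}

A sub-Riemannian \emph{geodesic} is a constant speed horizontal curve that minimizes length locally. By the maximum principle its short arcs lift to normal or to abnormal extremals. Montgomery~\cite{Mo} discovered that a geodesic may have only abnormal lifts. Liu and Sussmann~\cite{LS} showed that this is common in rank two, and Gol\'e and Karidi~\cite{GK} found such geodesics in a Carnot group. More recently it turned out that these strictly abnormal geodesics can be non-smooth~\cite{CJM} and can branch, even in analytic structures~\cite{RSS}.

Much less is known about their behaviour over long times. Closed geodesics exist on every compact contact sub-Riemannian manifold~\cite{LM}. In a Carnot group one would expect none, since the dilations would shrink a closed geodesic to a point through closed geodesics. The available results support this expectation. Bravo-Doddoli~\cite{BD} excluded periodic geodesics in the jet spaces of functions of one variable. Le Donne and Paddeu~\cite{LP} proved that in any Carnot group a normal geodesic leaves every compact set. To our knowledge the strictly abnormal case, and with it the question whether some Carnot group contains a closed geodesic, has remained open. Closed abnormal \emph{curves} are easy to produce; the difficulty is to make one locally minimizing.

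The aim of this paper is to answer the question in the affirmative. Our construction has features in common with the work of Beschastnyi and Medvedev~\cite{BM}, who obtained strictly abnormal geodesics on central extensions of three-dimensional Lie groups. Their geodesics are one-parameter subgroups. All the data along them are therefore constant, and the geodesic can be studied entirely through structure constants. A one-parameter subgroup of a Carnot group never closes up, so we first adjoin a rotation $A$ to the Lie algebra and look for a curve that is a one-parameter subgroup in the rotating frame. This leads to two algebraic conditions on a horizontal vector $u$. The element $A+u$ must be conjugate to $A$, and a certain quadratic form must be positive.

In Section~\ref{sec:alg} we construct a central extension in which both conditions hold. In Section~\ref{sec:geo} we deduce the main result, Theorem~\ref{thm:main}. It gives a Carnot group with growth vector $(4,9,13,14)$ in which the curve
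\[
t\mapsto \bigl(e^{it},\,2^{-1/2}e^{2it}\bigr)\in\C^2
\]
lifts to a closed analytic geodesic, for every left-invariant metric. The step cannot be lowered. A variant of the example has a geodesic that is dense in a two-dimensional torus. It also follows that a compact nilmanifold can carry contractible closed geodesics of every positive length.

In Section~\ref{sec:free} we turn to free Carnot groups, where rank two is allowed and closed geodesics turn out to be abundant. By Theorem~\ref{thm:dense}, from step eleven on every horizontal loop can be approximated, uniformly and in length, by closed geodesics of class $C^2$.

\section{A central extension of step four}\label{sec:alg}

\begin{definition}
A \emph{Carnot group} of step $s$ is a simply connected Lie group $G$ whose Lie algebra $\g=\g_1\oplus\dots\oplus\g_s$, with $\g_s\neq0$, is graded and is generated by $V=\g_1$. Its \emph{rank} is $\dim V$. The \emph{dilation} $\delta_\varepsilon$ acts on $\g_k$ as multiplication by $\varepsilon^k$.
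\end{definition}

We write $g\mapsto\bar g$ for the projection $G\to G/[G,G]=V$.

In this section $V=\C^2$, with its standard basis $e_1,e_2$ and real inner product $\langle\cdot,\cdot\rangle$. Let $J$ be multiplication by $i$, and put
\[
\omega(x,y)=\langle Jx,y\rangle,\qquad \Omega=e_1\wedge Je_1+e_2\wedge Je_2\in\Lambda^2V .
\]
Exterior powers and duals are taken over $\R$. Fix a number $\nu>1$ and let
\[
A=\operatorname{diag}(i,i\nu).
\]
We denote by the same letter the induced actions on $\Lambda^2V$ and $V^*$. Thus $A(x\wedge y)=Ax\wedge y+x\wedge Ay$ and $(A\xi)(x)=-\xi(Ax)$. Note that $A\Omega=0$.

The brackets will be built from the following combination of the curvature tensors of the sphere and of the complex projective plane:
\begin{equation}\label{eq:R}
\begin{aligned}
R(x\wedge y,v\wedge w)={}&5\bigl(\langle x,v\rangle\langle y,w\rangle-\langle x,w\rangle\langle y,v\rangle\bigr)\\
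&-\bigl(\omega(x,v)\omega(y,w)-\omega(x,w)\omega(y,v)\bigr)-2\,\omega(x,y)\,\omega(v,w).
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:R}
Formula \eqref{eq:R} defines a symmetric bilinear form on $\Lambda^2V$ with the following properties.
\begin{enumerate}
\item The sum of $R(x\wedge y,v\wedge w)$ over the cyclic permutations of $y,v,w$ is zero.
\item $R(A\sigma,\tau)+R(\sigma,A\tau)=0$ for all $\sigma,\tau\in\Lambda^2V$.
\item $R(\Omega,\cdot)=0$.
\item $R(x\wedge y,x\wedge y)\ge 2|x\wedge y|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each of the three terms of \eqref{eq:R} is skew in $x,y$, skew in $v,w$, and symmetric under the exchange of the two pairs. Let $S$ be the cyclic sum of $\omega(x,y)\omega(v,w)$. The cyclic sums of the three terms are $0$, $2S$ and $-2S$, which gives (1). Property (2) holds because $e^{tA}$ is unitary. If $x\wedge y$ is replaced by $\Omega$, the three terms become $5\omega(v,w)$, $-\omega(v,w)$ and $-4\omega(v,w)$, which gives (3). Finally,
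\[
R(x\wedge y,x\wedge y)=5|x\wedge y|^2-3\,\omega(x,y)^2,
\]
and $|\omega(x,y)|\le|x\wedge y|$.
\end{proof}

By (3), the form $R$ descends to $\Lambda^2V/\R\Omega$. Consider the graded vector space
\[
\g=\g_1\oplus\g_2\oplus\g_3\oplus\g_4=V\oplus\bigl(\Lambda^2V/\R\Omega\bigr)\oplus V^*\oplus\R Z
\]
with the skew-symmetric bracket of Table~\ref{tab:br}. Brackets of total degree greater than four are zero.

\begin{table}[h]
\caption{Structure equations; $x,y\in\g_1$, $\sigma,\tau\in\g_2$, $\xi\in\g_3$}\label{tab:br}
\begin{tabular}{cl}
\toprule
Degree & Brackets\\
\midrule
2 & $[x,y]=x\wedge y$\\
3 & $[x,\sigma]=\bigl(v\mapsto R(v\wedge x,\sigma)\bigr)$\\
4 & $[x,\xi]=\xi(Ax)\,Z,\qquad [\sigma,\tau]=R(A\sigma,\tau)\,Z$\\
\bottomrule
\end{tabular}
\end{table}

Set $AZ=0$ and $\hat\g=\R A\oplus\g$, with $[A,a]=Aa$ for $a\in\g$ and $\deg A=0$. Define a symmetric bilinear form $B$ on $\hat\g$ that pairs degree $k$ only with degree $4-k$:
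\[
B(A,Z)=1,\qquad B(x,\xi)=\xi(x),\qquad B(\sigma,\tau)=R(\sigma,\tau).
\]
The passage from $\g/\R Z$ to $\hat\g$ is an instance of the double extension of Medina and Revoy~\cite{MR}. We verify the properties we need directly.

\begin{proposition}\label{prop:alg}
The space $\g$ is the Lie algebra of a Carnot group $G$ with growth vector $(4,9,13,14)$. The map $A$ is a derivation of $\g$, and $B$ is an invariant form on the Lie algebra $\hat\g$.
\end{proposition}

\begin{proof}
The bracket $[\sigma,\tau]$ is skew by Lemma~\ref{lem:R}(2). The Jacobi identity has to be checked in degrees $(1,1,1)$ and $(1,1,2)$. In the first case it is Lemma~\ref{lem:R}(1). In the second case
\[
[x,[y,\sigma]]+[y,[\sigma,x]]+[\sigma,[x,y]]
=\bigl(R(Ax\wedge y,\sigma)+R(x\wedge Ay,\sigma)+R(A\sigma,x\wedge y)\bigr)Z,
\]
which vanishes by Lemma~\ref{lem:R}(2).

Clearly $[\g_1,\g_1]=\g_2$. A vector $v$ annihilated by $[\g_1,\g_2]$ satisfies $R(v\wedge x,v\wedge x)=0$ for all $x$, so it is zero by Lemma~\ref{lem:R}(4). Hence $[\g_1,\g_2]=\g_3$. Since $A\ne0$ on $V$, we have $[\g_1,\g_3]=\g_4$. The maps $e^{tA}$ preserve $R$ and commute with $A$, so they are automorphisms of $\g$.

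Invariance of $B$ means that $B([a,b],c)$ is unchanged by cyclic permutations of $a,b,c$. It can be non-zero only for triples of the form $(x,y,\sigma)$, $(A,x,\xi)$ and $(A,\sigma,\tau)$, in some order. For these triples all three cyclic permutations give, respectively, $R(x\wedge y,\sigma)$, $\xi(Ax)$ and $R(A\sigma,\tau)$.
\end{proof}

The group $G$ acts on $\hat\g$ by the adjoint action and preserves $B$. Put
\[
x_0=e_1+\nu^{-1/2}e_2,\qquad u_0=Ax_0=Je_1+\nu^{1/2}Je_2 .
\]
The next lemma is the reason why our curve will close up.

\begin{lemma}\label{lem:conj}
There is $g\in G$ with $\bar g=x_0$ and $\Ad_g(A+u_0)=A$.
\end{lemma}

\begin{proof}
We remove the components of $A+u_0$ one degree at a time. Dots stand for terms of degree at least three. Since $[x_0,A]=-u_0$,
\[
e^{\ad x_0}(A+u_0)=A+\tfrac12\,x_0\wedge u_0+\cdots .
\]
In $\Lambda^2V$ we have
\[
x_0\wedge u_0=\Omega+\sigma_0,\qquad \sigma_0=\nu^{1/2}e_1\wedge Je_2+\nu^{-1/2}e_2\wedge Je_1 .
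\]
The term $\Omega$ is zero in $\g_2$. The bivector $\sigma_0$ lies in the $A$-invariant subspace $\C e_1\wedge\C e_2$, on which the eigenvalues $\pm i(\nu\pm1)$ of $A$ are non-zero. Thus $\frac12\sigma_0=A\tau$ for some $\tau\in\g_2$, and applying $e^{\ad\tau}$ removes the component of degree two. As $A$ is invertible on $\g_3$, the component of degree three is removed in the same way by some $e^{\ad\xi}$ with $\xi\in\g_3$.

So $g=\exp\xi\,\exp\tau\,\exp x_0$ satisfies $\Ad_g(A+u_0)=A+cZ$ for some $c\in\R$. By invariance of $B$,
\[
2c=B(A+cZ,A+cZ)=B(A+u_0,A+u_0)=0. \qedhere
\]
\end{proof}

\section{Geodesics on Carnot groups and their periodicity}\label{sec:geo}

Let $G$ now be any Carnot group, with an inner product on $V$. An absolutely continuous curve $\gamma$ in $G$ is \emph{horizontal} if its \emph{control} $u=\gamma^{-1}\dot\gamma$ takes values in $V$. In that case $u$ is the velocity of $\bar\gamma$, and the length of $\gamma$ is the length of $\bar\gamma$.

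\begin{definition}
A \emph{geodesic} is a horizontal curve of non-zero constant speed such that every parameter value has a neighbourhood on which the curve is length minimizing. A \emph{closed geodesic} is a periodic geodesic defined on $\R$.
\end{definition}

On a Lie group the extremals of the maximum principle are restrictions of right-invariant one-forms~\cite{ABB}. For $\lambda\in\g^*$ we therefore write
\[
\lambda_t=\lambda\circ\Ad_{\gamma(t)} .
\]

\begin{definition}
A horizontal curve is \emph{normal} if $\lambda_t|_V=\langle u(t),\cdot\rangle$ for some $\lambda\in\g^*$ and all $t$. It is \emph{abnormal} if $\lambda_t|_V=0$ for some $\lambda\ne0$ and all $t$. It is \emph{strictly abnormal} if it is abnormal and not normal.
\end{definition}

Normal curves have constant speed, are real analytic, and extend to all times. We recall the argument that prevents them from closing up.

\begin{lemma}[Le Donne--Paddeu~\cite{LP}]\label{lem:normal}
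A non-constant normal curve $\gamma\colon\R\to G$ is injective and unbounded.
\end{lemma}

\begin{proof}
Let $\delta$ be the derivation equal to $k$ on $\g_k$. Working in $\R\delta\ltimes\g$, define a smooth function on $G$ by $\Theta(g)=\lambda(\delta-\Ad_g\delta)$. Then
\[
\frac{d}{dt}\Theta(\gamma(t))=\lambda_t([\delta,u])=\lambda_t(u)=|u|^2,
\]
which is a positive constant.
\end{proof}

To recognize abnormal geodesics we use the Goh condition and the strong generalized Legendre condition. Results of this type are due to Liu and Sussmann~\cite{LS} in rank two and to Agrachev and Sarychev~\cite{AS99}; see Boarotto~\cite{Bo} for a recent general version. We include a proof for Carnot groups, modelled on the estimates of~\cite{LS}, because its scheme is needed again in Section~\ref{sec:free}.

\begin{theorem}\label{thm:crit}
Let $\gamma(s)$ be a smooth horizontal curve whose control $u$ does not vanish. Suppose that for some $\lambda\in\g^*$ and all $s$:
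\begin{enumerate}
\item $\lambda_s$ vanishes on $\g_1\oplus\g_2$;
\item $Q_s(y)=\lambda_s([y,[u(s),y]])$ is positive for every $y\in V\setminus\R u(s)$.
\end{enumerate}
Then, for every inner product on $V$, the arc length parametrization of $\gamma$ is a geodesic.
\end{theorem}

\begin{proof}
The assumptions survive reparametrization, so let $|u|=1$. We work on a compact parameter interval and denote by $c,C$ positive constants that are uniform on it. Consider an arc of small length $T$, say $\gamma|_{[0,T]}$. Let $\eta\colon[0,\ell]\to G$ be a unit speed horizontal curve with the same endpoints, with control $w$ and length $\ell\le T$. We show that $\ell=T$.

The curve $\bar\eta$ stays within distance $T$ of $\bar\gamma(0)$. In tubular coordinates around $\bar\gamma$ it can be written as
\[
\bar\eta(t)=\bar\gamma(s(t))+y(t),\qquad y(t)\perp u(s(t)),\qquad |y|\le CT .
\]
Here $s$ and $y$ are Lipschitz, $s(0)=0$, $s(\ell)=T$ and $y(0)=y(\ell)=0$. Put
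\[
m=1-\langle w,u(s)\rangle=\tfrac12|w-u(s)|^2,\qquad E=\int_0^\ell m\,dt,\qquad \beta=\max|y| .
\]
We have $w=\dot s\,u+\dot y$. Differentiating $\langle y,u(s)\rangle=0$ gives $1-m=\dot s\,(1-\langle y,u'\rangle)$. Since $0\le m\le2$, it follows that
\begin{equation}\label{eq:sy}
\dot s=1-m+O(|y|),\qquad |\dot y|\le C(\sqrt m+|y|).
\end{equation}
Integrating the first relation, we get
\begin{equation}\label{eq:E}
T=\ell-E+O(\beta T),\qquad\text{hence}\qquad E\le C\beta T .
\end{equation}

Next we use the equality of the endpoints in $G$. Define $k(t)\in G$ by $\eta=k\,\gamma(s)\exp y$. Then $k(0)$ and $k(\ell)$ are the identity. The formula for the differential of $\exp$ gives
\[
b:=k^{-1}\dot k=\Ad_{\gamma(s)}\Bigl(e^{\ad y}w-\dot s\,u-\frac{e^{\ad y}-1}{\ad y}\,\dot y\Bigr).
\]
After substituting $w=\dot s\,u+\dot y$, the expression in parentheses becomes
\[
\dot s\,[y,u]+\tfrac12[y,\dot y]+\tfrac12\dot s\,[y,[y,u]]+\tfrac13[y,[y,\dot y]]+O(|y|^3).
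\]
Thus $|b|\le C|y|$. By assumption (1) the first two terms are annihilated by $\lambda_s$, so
\[
\lambda(b)=-\tfrac12\dot s\,Q_s(y)+O\bigl(|y|^2|\dot y|+|y|^3\bigr).
\]
The curve $\zeta=\log k$ satisfies $\dot\zeta=b+O(|\zeta||b|)$ and vanishes at both ends. Therefore
\[
\Bigl|\int_0^\ell b\,dt\Bigr|\le C\Bigl(\int_0^\ell|b|\,dt\Bigr)^2\le CT\int_0^\ell|y|^2dt .
\]
Applying $\lambda$, we obtain
\[
\int_0^\ell\dot s\,Q_s(y)\,dt\le C\int_0^\ell|y|^2|\dot y|\,dt+CT\int_0^\ell|y|^2dt .
\]
By assumption (2), $c|y|^2\le Q_s(y)\le C|y|^2$. We insert \eqref{eq:sy} and the inequality $\sqrt m\le\varepsilon+m/\varepsilon$, where $0<\varepsilon<1$. This gives
\[
c\int_0^\ell|y|^2dt\le C(\varepsilon+T)\int_0^\ell|y|^2dt+C\varepsilon^{-1}\beta^2E .
\]
Fix $\varepsilon$ small. For small $T$ we conclude that $\int|y|^2dt\le C\beta^2E$.

On the other hand, $|\dot y|\le C$ and $y(0)=0$, so $|y|\ge\beta/2$ on an interval of length $c\beta$. Hence $c\beta^3\le C\beta^2E$. Together with \eqref{eq:E} this yields $\beta\le CE\le CT\beta$. For small $T$ it forces $\beta=0$, and then $E=0$ and $\ell=T$ by \eqref{eq:E}.
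\end{proof}

We can now state the main result. Denote by $\alpha_t$ the automorphism of the group of Proposition~\ref{prop:alg} whose differential is $e^{tA}$.

\begin{theorem}\label{thm:main}
Let $G$ be the Carnot group of rank four and step four defined by Table~\ref{tab:br}, with an arbitrary inner product on its first layer. Let $g$ be as in Lemma~\ref{lem:conj}. Then
\[
\gamma(t)=\alpha_t(g)
\]
is a real analytic horizontal curve with $\bar\gamma(t)=(e^{it},\nu^{-1/2}e^{i\nu t})$. When parametrized by arc length it is a geodesic, and all its arcs are strictly abnormal.

If $\nu$ is rational, this geodesic is closed and its image is an embedded circle. If $\nu$ is irrational, its image is dense in an embedded two-dimensional torus.
\end{theorem}

\begin{proof}
In the semidirect product of $G$ and $\exp(\R A)$ we have $\gamma(t)=\exp(tA)\,g\exp(-tA)$. By Lemma~\ref{lem:conj},
\[
\Ad_{\gamma(t)^{-1}}A=\Ad_{\exp(tA)}\Ad_{g^{-1}}A=A+e^{tA}u_0 .
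\]
Consequently
\[
\gamma^{-1}\dot\gamma=\Ad_{\gamma^{-1}}A-A=e^{tA}u_0=:u(t),
\]
so $\gamma$ is horizontal. Its projection is $e^{tA}x_0$.

Let $\lambda$ be the restriction of $B(A,\cdot)$ to $\g$. By invariance of $B$,
\[
\lambda_t=B\bigl(A+u(t),\,\cdot\,\bigr).
\]
The element $A$ pairs only with $\g_4$, and $u(t)$ pairs only with $\g_3$. Hence $\lambda_t$ vanishes on $\g_1\oplus\g_2$. Moreover, for $y\in V$,
\[
\lambda_t([y,[u,y]])=B\bigl(u,[y,u\wedge y]\bigr)=R(u\wedge y,u\wedge y),
\]
which is positive for $y\notin\R u$ by Lemma~\ref{lem:R}(4). So $\gamma$ is abnormal, and Theorem~\ref{thm:crit} shows that it is a geodesic.

The closure of $\{e^{tA}\}$ in $U(2)$ is a circle for rational $\nu$ and the diagonal torus for irrational $\nu$. This compact group acts on $G$ by automorphisms. It acts freely on the orbit of $g$, because both coordinates of $\bar g=x_0$ are non-zero. This proves the last two assertions. In particular $\gamma$ is bounded.

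Finally, the arc length parametrization of $\gamma$ is analytic. If one of its arcs were normal, the whole curve would be normal by analytic continuation. This would contradict Lemma~\ref{lem:normal}.
\end{proof}

\begin{corollary}
There is a compact sub-Riemannian nilmanifold of dimension $14$ that has contractible closed geodesics of every positive length.
\end{corollary}

\begin{proof}
For $\nu=2$ the structure constants in Table~\ref{tab:br} are rational. By Mal'cev's criterion $G$ has a cocompact lattice $\Gamma$. The dilates $\delta_\varepsilon\circ\gamma$ are closed geodesics of all positive lengths, and the covering $G\to\Gamma\backslash G$ is a local isometry.
\end{proof}

The step in Theorem~\ref{thm:main} is optimal. This follows from Lemma~\ref{lem:normal} and the reduction argument of Tan and Yang~\cite{TY}, which we repeat. It relies on the Goh condition~\cite{AS96,ABB}: if a constant speed length minimizer is not normal, then there is $\lambda\neq0$ such that $\lambda_t$ vanishes on $\g_1\oplus\g_2$ for all $t$.

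\begin{proposition}
In a Carnot group of step at most three, every geodesic $\gamma\colon\R\to G$ is injective and unbounded.
\end{proposition}

\begin{proof}
Take a minimizing arc of $\gamma$ and translate it so that it starts at the identity. Let $W\subset V$ be the span of the points $\bar\gamma(t)$ of this arc, and let $\h=\h_1\oplus\h_2\oplus\h_3$ be the subalgebra generated by $W$. The arc lies in the corresponding Carnot subgroup $H$ and is minimizing there.

Suppose that it is not normal in $H$, and let $\lambda\in\h^*$ be given by the Goh condition. At the initial time we see that $\lambda$ vanishes on $\h_1\oplus\h_2$. For $\sigma\in\h_2$ we then have $0=\lambda_t(\sigma)=\lambda([\bar\gamma(t),\sigma])$. So $\lambda$ also vanishes on $\h_3$, which is impossible.

Thus every short arc is normal in some subgroup, and $\gamma$ is analytic. By analytic continuation, a left translate of $\gamma$ is a normal curve of a single subgroup $H$. Lemma~\ref{lem:normal} applies.
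\end{proof}

\begin{remark}
We add a word of explanation, not used in the proofs. Left translates of a closed curve are closed. Hence the positive form $Q$ must be balanced over a period by lower order terms of the second variation. For Engel structures the lower order term is the invariant $\Delta$ of~\cite{BM}, whose positivity makes the Jacobi fields oscillate. Here this role is played by the bracket $[\g_2,\g_2]$ in the central extension.
\end{remark}

\section{Density of closed geodesics in free Carnot groups}\label{sec:free}

In this section $G$ is the free Carnot group of rank $r\ge2$ and step $s\ge11$, with any inner product on $V$. By Chen's description of the free nilpotent group, two horizontal curves with the same endpoints have projections with the same iterated integrals of length at most $s$. A product of iterated integrals is a linear combination of iterated integrals whose length is the sum of the lengths. So the two projections give the same integral to every one-form on $V$ with polynomial coefficients of degree at most $10$.

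A geodesic cannot have a corner~\cite{HL}. We show that in $G$ every corner can be rounded off, at an arbitrarily small scale, so that the result is a geodesic. For $a>0$ let $F$ be the convex $C^2$ function determined by
\[
F(x)=0\ \text{ for }x\le0,\qquad F''(x)=a\max\{0,\,x(1-x)\}.
\]
On $[0,1]$ it equals $f(x)=a(x^3/6-x^4/12)$, and on $[1,\infty)$ it is affine with slope $a/6$.

The proof below detects the graph of $F$ by a one-form $P^2dx$. We borrow this device from the non-smooth minimizers of~\cite{CJM}. Minimizers with interior singularities and branching were constructed in~\cite{RSS}. What we need here is an arc that leaves one straight line and joins another.

\begin{lemma}\label{lem:elbow}
Let $(x,y)$ be orthonormal coordinates on a plane in $V$. The unit speed horizontal lifts of the graph $y=F(x)$ are geodesics of $G$.
\end{lemma}

\begin{proof}
Fix $x_*\in\R$, and take an arc of the graph of small length $T$ through the point over $x_*$. Suppose that a horizontal curve of length at most $T$ joins the endpoints of the lifted arc. Project it to $V$, then orthogonally to the plane, and parametrize the result by arc length. We obtain a curve $(x(t),y(t))$, $0\le t\le\ell\le T$, with velocity $w$ and with the same endpoints as the arc. It satisfies
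\begin{equation}\label{eq:mom}
\int_0^\ell P^2\,\dot x\,dt=0
\end{equation}
for every polynomial $P(x,y)$ of degree at most $5$ that vanishes on the arc. It suffices to prove that $\ell=T$. The constants $c,C$ below depend only on $a$ and $x_*$.

Let $\tau(x)=(\cos\theta,\sin\theta)$ be the unit tangent of the graph, so that $\tan\theta=F'(x)$. Put
\[
Y=y-F(x),\qquad \kappa=(\sin\theta)'=F''\cos^3\theta\ge0,\qquad m=1-\langle w,\tau(x)\rangle,\qquad E=\int_0^\ell m\,dt .
\]
Then $|Y|\le CT$ and $0\le E\le2T$. We have $\langle w,\tau\rangle=\dot x/\cos\theta+\dot Y\sin\theta$, and $Y$ vanishes at both ends. Integration by parts gives
\begin{equation}\label{eq:cal}
E=\ell-T+\int_0^\ell\kappa Y\dot x\,dt\le\int_0^\ell\kappa Y\dot x\,dt .
\end{equation}
If $E=0$, then $w=\tau(x)$, the curve follows the graph, and $\ell=T$. We assume that $E>0$ and derive a contradiction.

Since $|w-\tau|=\sqrt{2m}$ and $\cos\theta$ is bounded away from zero,
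\begin{equation}\label{eq:xdot}
\dot x\ge\cos\theta-\sqrt{2m}\ge c-Cm .
\end{equation}
This has two consequences. First, for every bounded function $\varphi(t)\ge0$,
\begin{equation}\label{eq:phi}
\int_0^\ell\varphi\,dt\le C\int_0^\ell\varphi\,\dot x\,dt+CE\sup\varphi .
\end{equation}
Second, the negative part of $\dot x$ is at most $Cm$. Writing $Y_+=\max\{Y,0\}$, we get $\kappa Y\dot x\le\kappa Y_++CTm$. For small $T$, inequality \eqref{eq:cal} then implies
\begin{equation}\label{eq:gain}
E\le2\int_0^\ell\kappa Y_+\,dt .
\end{equation}

Let $P$ be one of the polynomials in \eqref{eq:mom}, to be chosen below independently of $T$. Let $\beta$ be the maximum of $|P|$ along our curve. By \eqref{eq:mom} and \eqref{eq:phi}, $\int P^2dt\le C\beta^2E$. Along the curve $P$ is $C$-Lipschitz and starts at zero, so $\int P^2dt\ge c\beta^3$. Therefore
\begin{equation}\label{eq:P}
\beta\le CE,\qquad \int_0^\ell P^2dt\le CE^3 .
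\end{equation}

If $x_*\notin\{0,1\}$, then $F$ is a polynomial of degree at most four near $x_*$, and we take $P=Y$. Now \eqref{eq:gain} and \eqref{eq:P} give $E\le CTE$, which is impossible for small $T$.

Let $x_*\in\{0,1\}$, and let $l$ be the affine function tangent to $F$ at $x_*$. The difference $f-l$ has a zero of order exactly three at $x_*$, and $F=\max\{f,l\}$ nearby. We take
\[
P=(y-f(x))(y-l(x))=Y\bigl(Y+|f-l|\bigr).
\]
With $\rho=|x-x_*|$ we have
\[
\kappa\le C\rho,\qquad Y_+\le|P|^{1/2},\qquad \rho^3\,Y_+\le C|P| .
\]
Let $\varepsilon>0$. The elementary inequalities $z^{1/2}\le1+z^2$ and $2zz'\le z^2+z'^2$ give
\begin{align*}
\rho Y_+&\le\varepsilon|P|^{1/2}\le\varepsilon^{-8}P^2+\varepsilon^4 &&\text{if }\rho\le\varepsilon,\\
\rho Y_+&\le C\rho^{-2}|P|\le C\bigl(\varepsilon^{-8}P^2+\varepsilon^8\rho^{-4}\bigr)&&\text{if }\rho\ge\varepsilon .
\end{align*}
Thus $\kappa Y_+\le C(\varepsilon^{-8}P^2+\varphi)$, where $\varphi=\min\{\varepsilon^4,\varepsilon^8\rho^{-4}\}$. The function $\varphi$ depends only on $x$, so
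\[
\int_0^\ell\varphi\,\dot x\,dt\le\int_\R\varphi\,dx\le C\varepsilon^5 .
\]
Combining \eqref{eq:phi}, \eqref{eq:gain} and \eqref{eq:P}, we arrive at
\[
E\le C\bigl(\varepsilon^{-8}E^3+\varepsilon^5+\varepsilon^4E\bigr).
\]
The choice $\varepsilon=E^{3/13}$ yields $E\le CE^{15/13}$. Since $0<E\le2T$, this is impossible for small $T$.
\end{proof}

\begin{definition}
Let $v,v'\in V$ be unit vectors. An \emph{elbow} from $v$ to $v'$ is an arc in $V$ with the following property. When it is preceded by a ray of direction $v$ and followed by a ray of direction $v'$, the resulting curve is $C^2$ and lifts to a geodesic.
\end{definition}

Elbows exist for all $v$ and $v'$. If the angle $\vartheta$ between them lies in $(0,\pi/2)$, take the graph of $F$ over $[0,1]$ with $a=6\tan\vartheta$. For a larger angle, use three such arcs separated by segments. For $v=v'$, use a segment. Because $G$ has dilations, a rescaled elbow is again an elbow.

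\begin{theorem}\label{thm:dense}
Let $G$ be a free Carnot group of rank at least two and step at least eleven. Every horizontal curve $\eta\colon[0,1]\to G$ is a uniform limit of reparametrized $C^2$ geodesics that have the same endpoints as $\eta$ and whose lengths tend to the length of $\eta$. If $\eta(0)=\eta(1)$, these geodesics can be chosen closed.
\end{theorem}

\begin{proof}
By a polygon we mean a horizontal lift of a polygonal line in $V$. We use two facts from the standard proof of the Rashevskii--Chow theorem~\cite{ABB}. Sufficiently close points are joined by an arbitrarily short polygon. There are also arbitrarily short polygons whose endpoint, as a function of the lengths of the edges, has surjective differential.

Inscribe polygonal lines in $\bar\eta$ with mesh tending to zero. Their velocities converge in $L^1$ to the control of $\eta$. Their lifts from $\eta(0)$ therefore converge to $\eta$ uniformly and in length. Correct the endpoint of each lift by a short polygon. Then append a short polygon of the second kind, followed by its reverse.

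It is thus enough to treat the case where $\eta$ is a polygon, with unit directions $v_1,\dots,v_N$ and edge lengths $t^0=(t^0_1,\dots,t^0_N)$, all positive, such that
\[
t\mapsto\exp(t_1v_1)\cdots\exp(t_Nv_N)
\]
is a submersion at $t^0$.

Put $v_{N+1}=v_1$. For each $i$ choose an elbow from $v_i$ to $v_{i+1}$, and let $g_i$ be the endpoint of its lift from the identity. Insert this elbow, rescaled by $\varepsilon>0$, after the $i$-th edge. With edge lengths $t$, the new horizontal curve ends at
\[
\Phi(t,\varepsilon)=\eta(0)\exp(t_1v_1)\,\delta_\varepsilon(g_1)\cdots\exp(t_Nv_N)\,\delta_\varepsilon(g_N).
\]
In exponential coordinates $\Phi$ is a polynomial in $(t,\varepsilon)$. We have $\Phi(t^0,0)=\eta(1)$, and $\Phi(\cdot,0)$ is a submersion at $t^0$. By the implicit function theorem, for small $\varepsilon$ there is $t(\varepsilon)$ with $\Phi(t(\varepsilon),\varepsilon)=\eta(1)$ and $t(\varepsilon)\to t^0$ as $\varepsilon\to0$.

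All edge lengths $t_i(\varepsilon)$ are positive, so the corresponding curve is a $C^2$ geodesic by the definition of an elbow. As $\varepsilon\to0$ it converges to $\eta$ uniformly, after reparametrization, and in length. If $\eta(0)=\eta(1)$, the last elbow joins the last edge to the first one. The periodic extension is then a geodesic at the base point as well.
\end{proof}

\begin{remark}
The closed geodesics of Theorem~\ref{thm:dense} are only piecewise analytic, and different arcs are shown to be minimizing by different covectors. In Theorem~\ref{thm:main}, by contrast, a single periodic abnormal extremal serves along the whole curve. We have not determined the least step that admits a closed geodesic in ranks two and three; it lies between four and eleven. We also do not know whether analytic closed geodesics exist in these two ranks.
\end{remark}

\end{document}
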